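# Stochastic trends in non-Gaussian state space models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the asymptotic theory of the exact maximum likelihood estimator in state space models that combine a nonstationary latent trend with non-Gaussian observations. The trend is a Gaussian ARFIMA process of any order $d>1/2$, and the order may be estimated. Under additive noise, which covers stochastic volatility and need not be log-concave, the estimator is consistent, asymptotically normal and efficient. For Poisson, negative binomial and censored data it is $\sqrt n$-consistent and mixed normal, with information proportional to the time that the limiting trend spends above zero. Likelihood ratio statistics are asymptotically chi-squared in both cases. For binary data we show that the rate $\sqrt n$ is unattainable.

**JEL-Classification.** C13, C22, C25

## 1 Introduction

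Non-Gaussian state space models are a standard tool for trending counts, volatilities and series with outliers. The dynamic generalized linear models of West, Harrison and Migon (1985), the structural models of Durbin and Koopman (2000) and the random walk volatility model of Harvey, Ruiz and Shephard (1994) all allow a stochastic trend in the latent state. Such models are routinely fitted by maximizing a numerical approximation to the exact likelihood.

The available theory of maximum likelihood (ML) does not cover this practice. The results of Bickel, Ritov and Rydén (1998), Jensen and Petersen (1999), Douc, Moulines and Rydén (2004) and Douc, Moulines, Olsson and van Handel (2011) require a positive recurrent latent chain. Lehéricy and Touron (2021) add deterministic trends to a finite chain. Zhang and Xiao (2026) prove local asymptotic normality for a fractional volatility model with log-chi-square noise, but their latent process is stationary.

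For stochastic trends, the results we know of concern linear Gaussian models (e.g. Chang, Miller and Park, 2009), observed trends (Park and Phillips, 2000, 2001; Hualde and Robinson, 2011), or periodogram-based estimators (Hurvich, Moulines and Soulier, 2005). We are not aware of a consistency result even for the Poisson local level model.

There are three obstacles. The likelihood has no closed form. The latent process has no stationary distribution and, if its order is fractional, no finite-dimensional Markov representation. Finally, the precision of a count depends on the level of the trend, so the normalized log likelihood need not have a deterministic limit.

We solve the problem for additive noise and for count and censored data, for every nonstationary order of integration. We prove local asymptotic (mixed) normality, identify the random information, and obtain the limit distribution of the global ML estimator and of likelihood ratio statistics. In particular, the hypothesis that a latent log intensity or log volatility has a unit root can be tested against fractional alternatives with chi-squared critical values.

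The main technical step shows that, given the data, distant parts of the trend are nearly independent, whatever the shape of the noise distribution. Nonstationarity helps here. The precision matrix of the trend decays at rate $j^{-1-2d}$, so the interaction across a given date is summable when $d>1/2$.

Several ideas are borrowed. Bounded interaction across a point is the classical condition for the absence of phase transitions in one dimension (Ruelle, 1968). We exploit it by exchanging two conditionally independent copies of the trend on the random clusters of Edwards and Sokal (1988). Related swapping arguments appear in van den Berg (1993), Sheffield (2005) and Adhikari and Cao (2022). The passage from complete to observed data follows Le Cam and Yang (1988), as applied to hidden Markov models by Bickel and Ritov (1996). Zhang and Xiao (2026) also obtain the limiting information by comparing blocks of different lengths. The global analysis uses the method of Ibragimov and Has'minskii (1981).

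Section 2 introduces the model and the decoupling theorem. Section 3 develops the likelihood theory. Section 4 treats specific models, including binary data, and section 5 concludes. Proofs are deferred to the appendix.

## 2 A setup for partially observed stochastic trends

We begin with the model and its assumptions, and then state the property of the smoothing distribution on which the later results rest. Let
$$
a_\theta(L)_+x_t=\eta_t,\qquad v_t=x_t+\varepsilon_t,\qquad y_t\sim q(\cdot\mid v_t),\qquad t=1,\dots,n, \tag{1}
$$
where $a_\theta(z)=(1-z)^{d(\theta)}b_\theta(z)$. The subscript $+$ means that $x_t=0$ for $t\le0$. The $\eta_t$ are independent $N(0,1)$, and the $\varepsilon_t$ are iid and independent of $\eta$. Given $(x,\varepsilon)$, the $y_t$ are drawn independently from a kernel $q$ that does not depend on $\theta$. Only $y=(y_1,\dots,y_n)$ is observed.

The parameter space $\Theta\subset\mathbb R^k$ is compact, and the true value $\theta_0$ is an interior point. The model is defined on an open set containing a compact neighborhood $\Theta^+$ of $\Theta$. We write $d=d(\theta_0)$ and $H=d-1/2$.

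**Assumption 1.** The function $d(\theta)$ and the real Taylor coefficients of $\log b_\theta(z)$ are twice continuously differentiable in $\theta$. These coefficients and their first two derivatives decay geometrically, uniformly on $\Theta^+$. The true order satisfies $d>1/2$.

This covers ARIMA and ARFIMA trends with a stable and invertible ARMA part, the innovation scale being absorbed in $b_\theta$. The parameter space may contain orders below $1/2$.

**Assumption 2.** The noise has a strictly positive density $f_\theta$ with respect to a fixed $\sigma$-finite measure, and $\theta\mapsto f_\theta(e)$ is continuously differentiable for each $e$. The score $\dot l_\theta=\partial_\theta\log f_\theta$ satisfies $\sup_{\Theta^+}\mathrm E_\theta|\dot l_\theta(\varepsilon_1)|^{4k}<\infty$. Moreover, $\mathrm E_{\theta_0}|\varepsilon_1|^p<\infty$ for some $p>2$.

Any known law with such a moment is allowed, including discrete laws and $\varepsilon_t=0$.

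**Assumption 3.** One of the following holds.

- **(D)** Direct observation: $y_t=v_t$.
- **(C)** Count or censored observation: $y_t\ge0$, $p\ge1/H$, and there is a measurable function $\rho$ with $\rho(0)=0$ such that, for all $m>0$ and $M\ge1$,
$$
\begin{aligned}
\sup_{v\in\mathbb R}\ q\big(\{y:\ \max(\rho(y),v)\ge M,\ |\rho(y)-v|>M^{-m}\}\mid v\big)&\le C_mM^{-m},\\
\sup_{v\le-M}\ q(\{y\ne0\}\mid v)&\le C_mM^{-m}.
\end{aligned}\tag{2}
$$

In case (C), large positive values of $v_t$ can be read off from $y_t$, whereas large negative values produce zeros. Nothing is required in between.

Identification is expressed through the differenced signal. Fix a positive integer $\nu\ge1+\max_{\Theta^+}d(\theta)$. For a real polynomial $\mu(z)=\sum_j\mu_jz^j$ divisible by $(1-z)^\nu$, the limit of $\mathrm E_\theta e^{i\mu(L)v_t}$ as $t\to\infty$ is
$$
\varphi_\theta(\mu)=\exp\Big\{-\frac1{4\pi}\int_{-\pi}^{\pi}\Big|\frac{\mu(e^{i\omega})}{a_\theta(e^{i\omega})}\Big|^2d\omega\Big\}\prod_j\mathrm E_\theta e^{i\mu_j\varepsilon_1}.
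$$

**Assumption 4.** If $\theta\in\Theta$ and $\varphi_\theta(\mu)=\varphi_{\theta_0}(\mu)$ for all such $\mu$, then $\theta=\theta_0$. If $h'\partial_\theta\varphi_{\theta_0}(\mu)=0$ for all such $\mu$, then $h=0$.

From now on, probabilities and parameter-dependent quantities without a subscript refer to $\theta_0$, and $\|\cdot\|_m$ is the $L^m$ norm. Put $\gamma=1/(8d)$ and $R=\lceil n^{1-\gamma}\rceil$. For an integer interval $I=(\alpha,\beta]\subset\{1,\dots,n\}$ define
$$
I^\circ=(\alpha+R,\beta-R],\qquad \mathcal V_I=\sigma(v_t:t\in I),\qquad \mathcal O_I=\sigma(x_t,\varepsilon_t:t\le n,\ t\notin I).
$$

**Theorem 2.1.** *Under assumptions 1 and 2 there are $C,c>0$ such that, for every $n$, every $I$ and every function $F$ of $(x_t,\varepsilon_t)_{t\in I^\circ}$,*
$$
\big\|\mathrm E(F\mid\mathcal V_I\vee\mathcal O_I)-\mathrm E(F\mid\mathcal V_I)\big\|_2\le Cn^{-c}\|F\|_4 .
$$

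The proof is given in appendix A.1. Once the signal is known on a block, revealing all latent variables outside the block has almost no effect on its interior.

## 3 Maximum likelihood estimation

We first construct the information matrix, then expand the likelihood ratio, and finally turn to the estimator.

Let $\mathcal L_n(\theta)$ be the likelihood of $y$, and let $\Lambda_n(h)$ be the likelihood ratio of $\theta_0+h/\sqrt n$ against $\theta_0$ for the complete data $(x,\varepsilon,y)$. Then
$$
Z_n(h):=\frac{\mathcal L_n(\theta_0+h/\sqrt n)}{\mathcal L_n(\theta_0)}=\mathrm E(\Lambda_n(h)\mid y). \tag{3}
$$
The ML estimator $\hat\theta_n$ is any measurable maximizer of $\mathcal L_n$ over $\Theta$.

### 3.1 The information matrix

Write $\partial_\theta\log a_\theta(z)|_{\theta_0}=\sum_{j\ge0}\lambda_jz^j$ and set
$$
S_I=\sum_{t\in I}\Big\{\lambda_0(1-\eta_t^2)-\eta_t\sum_{s\in I,\,s<t}\lambda_{t-s}\eta_s+\dot l(\varepsilon_t)\Big\}.
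$$
The complete-data score is $S=S_{(0,n]}$, and $n^{-1}\mathrm{Var}(S)$ converges to
$$
\mathcal J^c=2\lambda_0\lambda_0'+\sum_{j\ge1}\lambda_j\lambda_j'+\mathrm E\,\dot l(\varepsilon_1)\dot l(\varepsilon_1)'.
$$
The information in $v=(v_1,\dots,v_n)$ is $V_n=\mathrm{Var}\{\mathrm E(S\mid v)\}$.

**Lemma 3.1.** *Under assumptions 1 and 2, $V_n/n=\mathcal J+O(n^{-c})$ for some $c>0$ and some matrix $0\preceq\mathcal J\preceq\mathcal J^c$.*

### 3.2 Local asymptotic mixed normality

Let $W$ be a Brownian motion and $X(r)=\int_0^r(r-s)^{d-1}dW(s)$. In case (D) put $A_n=A=1$. In case (C) put
$$
A_n=\frac1n\sum_{t=1}^n\mathbf 1(y_t\ne0),\qquad A=\int_0^1\mathbf 1(X(r)>0)\,dr .
$$
Then $A>0$ almost surely. Let $\zeta\sim N(0,\mathrm{Id}_k)$ be independent of $A$, and let $\Delta_n=n^{-1/2}\mathrm E(S\mid y)$.

**Theorem 3.2.** *Under assumptions 1 to 3, uniformly for $h$ in compact sets,*
$$
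\log Z_n(h)=h'\Delta_n-\tfrac12A_n\,h'\mathcal Jh+o_p(1), \tag{4}
$$
*and $(\Delta_n,A_n)\xrightarrow{d}(A^{1/2}\mathcal J^{1/2}\zeta,\ A)$.*

Thus periods in which the trend is positive are asymptotically as informative as direct observation of $v_t$. The remaining periods contribute nothing at first order.

### 3.3 Asymptotic distribution of the ML estimator

**Theorem 3.3.** *Under assumptions 1 to 4, $\mathcal J$ is positive definite, $\hat\theta_n$ is consistent, and*
$$
\sqrt n(\hat\theta_n-\theta_0)=(A_n\mathcal J)^{-1}\Delta_n+o_p(1)\xrightarrow{d}A^{-1/2}\mathcal J^{-1/2}\zeta. \tag{5}
$$
*Moreover, $(nA_n\mathcal J)^{1/2}(\hat\theta_n-\theta_0)\xrightarrow{d}\zeta$. If $\theta_0$ satisfies $k_0$ independent linear restrictions, twice the log likelihood ratio for testing them converges in distribution to $\chi^2_{k_0}$.*

The proofs of these three results are in appendix A.2. The expansion in (5) is the one that characterizes efficient estimators in the convolution theorem for locally asymptotically mixed normal models (Jeganathan, 1982). In case (D) this is the usual asymptotic efficiency.

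## 4 Stochastic trends in volatility, counts and binary data

For concreteness let $a_\theta(z)=(1-z)^{d(\theta)}/\sigma$, with unknown order and scale. Let the noise law either be known or have one further parameter whose variance map is injective with nonzero derivative.

In the examples below, assumption 4 follows from second moments. Differentiating $\varphi_\theta(s\mu)$ twice at $s=0$ identifies
$$
\sigma^2|1-e^{i\omega}|^{-2d(\theta)}+\mathrm{Var}_\theta(\varepsilon_1).
$$
The pole at zero determines the order and the scale, and the constant then determines the noise parameter. The same argument applied to the derivative in $\theta$ gives the second part of the assumption.

**Volatility and heavy tails.** For returns $e^{x_t/2}e_t$ with iid Gaussian or Student $t$ shocks $e_t$ of known law, the signs are ancillary and the log squared returns equal $x_t+\log e_t^2$. This is case (D). So is a trend observed with Student $t$ noise of unknown scale and known degrees of freedom above two. In both models $\sqrt n(\hat\theta_n-\theta_0)\xrightarrow{d}N(0,\mathcal J^{-1})$.

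**Counts and censoring.** Let $q(\cdot\mid v)$ be Poisson with mean $e^v$, and take $\rho(y)=\log\max(y,1)$. The first probability in (2) is at most $e^{-M/2}$ for $v<M/2$, by Markov's inequality. It is at most $4M^{2m}e^{-M/2}$ for $v\ge M/2$, by Chebyshev's inequality. The second probability is at most $e^{-M}$. Hence (C) holds.

The choice $\varepsilon_t=0$ gives the Poisson model. Taking $e^{\varepsilon_t}$ gamma distributed with mean one gives the negative binomial model with unknown dispersion. The Tobit model $y_t=\max(v_t,0)$ satisfies (2) with $\rho(y)=y$.

For the Poisson model $\mathcal J=\mathcal J^c$. With the parametrization $(d,\log\sigma)$ this equals $\mathrm{diag}(\pi^2/6,\,2)$, so
$$
\sqrt{nA_n}\,(\hat d_n-d)\xrightarrow{d}N(0,6/\pi^2).
$$
In the Poisson local level model, where $d=1$ is known,
$$
\sqrt n(\log\hat\sigma_n-\log\sigma_0)\xrightarrow{d}\zeta/\sqrt{2A},
$$
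and $A$ has the arcsine law. This limit has no finite first moment, although the likelihood ratio statistic is asymptotically $\chi_1^2$.

**Binary data.** Assumption 3 requires an informative tail, and the next result shows that some such condition is needed. It parallels the slow rates found by Park and Phillips (2000) for observed integrated regressors.

**Theorem 4.1.** *Let $x_t=\sigma x_t^*$, where $x^*$ is a trend of known law that satisfies assumption 1. Let $y_t$ be Bernoulli with success probability $(1+e^{-x_t})^{-1}$. For $\sigma_1,\sigma_2$ in a compact subset of $(0,\infty)$, the Kullback–Leibler divergence between the laws of $y$ is at most*
$$
C(\sigma_1-\sigma_2)^2\sum_{t=1}^n t^{-H}.
$$
*Consequently, the locally uniform rate for estimating $\sigma$ is at most $n^{(3-2d)/4}$ if $d<3/2$, and at most $\sqrt{\log n}$ if $d=3/2$. If $d>3/2$, no consistent estimator exists.*

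## 5 Conclusion

Exact maximum likelihood is consistent and efficient in a broad class of non-Gaussian state space models with a stochastic trend of any order $d>1/2$. The limit is normal under additive noise. For counts and censored data it is mixed normal, and the mixing variable is consistently estimated by the fraction of nonzero observations. Likelihood ratio tests keep their usual critical values.

The results assume Gaussian trend innovations, zero initial values and no regressors. In case (C) they describe samples in which the trend moves far from zero, and we have not studied their accuracy in small samples. For binary data we have only bounded the attainable rate and have not derived a limit distribution.

## A Mathematical appendix

The constants $C,c>0$ may change from line to line and do not depend on $n$ or $I$. For matrices, $\|\cdot\|$ and $\|\cdot\|_F$ denote the operator and Frobenius norms. Let $D$ be the lower triangular Toeplitz matrix with $Dx=\eta$.

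Let $a_j$ and $\psi_j$ be the coefficients of $a(z)$ and $1/a(z)$, and let $\bar Q_j$ be the Fourier coefficients of $|a(e^{i\omega})|^2$. Convolving the explicit coefficients of $(1-z)^{\pm d}$ and $|1-e^{i\omega}|^{2d}$ with geometrically decaying sequences gives
$$
|a_j|\le C(1+j)^{-1-d},\quad |\bar Q_j|\le C(1+|j|)^{-1-2d},\quad |\lambda_j|\le \frac C{1+j},\quad ct^H\le\|x_t\|_2\le Ct^H. \tag{A.1}
$$

We use two standard facts. First, $\|\eta'B\eta-\mathrm{tr}B\|_m\le C_m\|B\|_F$ for every matrix $B$ and finite $m$. Second, $n^{-H}x_{\lfloor n\cdot\rfloor}$ converges weakly in $D[0,1]$ to a positive multiple of the continuous process $X$ (Marinucci and Robinson, 2000).

### A.1 Proofs for section 2

**Proof of Theorem 2.1.** We may assume that $F$ is real, $I^\circ\neq\emptyset$ and $n$ is large. Extend the trend to time $N=n^2$. The noise outside $I$ is independent of $(x,\varepsilon_I)$. It therefore suffices to bound
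$$
G=\mathrm E\{F\mid v_I,\ (x_t)_{t\le N,\,t\notin I}\}-\mathrm E(F\mid v_I).
$$
The precision matrix of $(x_1,\dots,x_N)$ has entries $Q_{st}=\bar Q_{t-s}-\sum_{i>N}a_{i-s}a_{i-t}$. For $s\le n$, (A.1) yields
$$
|Q_{st}|\le C(1+|t-s|)^{-1-2d}+CN^{-1-d}(N+1-t)^{-d}. \tag{A.2}
$$
If also $t\le n$, the second term can be absorbed in the first.

*Step 1: a symmetry.* Given $v_I$, the law of $x$ has density proportional to $e^{-x'Qx/2}$ with respect to a product measure. Its factors are the law of $v_t-\varepsilon_t$, with $v_t$ fixed, for $t\in I$, and Lebesgue measure for $t\notin I$.

Draw two conditionally independent copies $x^{(1)},x^{(2)}$. Set $\delta=x^{(1)}-x^{(2)}$, and $\varepsilon^{(i)}=v-x^{(i)}$ on $I$. Unconditionally, each pair $(x^{(i)},\varepsilon_I^{(i)})$ has the law of $(x,\varepsilon_I)$. Hence $\|\delta_t\|_2\le C$ on $I$, and $\|\delta_t\|_2\le Ct^H$ elsewhere.

The conditional density of the two copies is proportional to
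$$
\exp\Big\{-\tfrac14(x^{(1)}+x^{(2)})'Q(x^{(1)}+x^{(2)})-\tfrac14\sum_tQ_{tt}\delta_t^2\Big\}\prod_{s<t}e^{\kappa_{st}},\qquad \kappa_{st}=-\tfrac12Q_{st}\delta_s\delta_t .
$$
Given the copies, declare each pair $\{s,t\}$ open, independently, with probability
$$
1-e^{-|\kappa_{st}|-\kappa_{st}}\le1-e^{-|Q_{st}\delta_s\delta_t|}.
$$
In the joint density of copies and open pairs, a closed pair has weight $e^{-|\kappa_{st}|}$. An open pair has weight $e^{\kappa_{st}}-e^{-|\kappa_{st}|}$.

Let $\mathcal C$ be the set of dates joined to $I^\circ$ by open paths, including $I^\circ$ itself. Exchange $x_t^{(1)}$ and $x_t^{(2)}$ for all $t\in\mathcal C$, keeping the open pairs fixed. This preserves the reference measure, the sum of the copies and each $|\delta_t|$. It also preserves $\kappa_{st}$ on open pairs, because none of them leaves $\mathcal C$. The exchange therefore preserves the joint law.

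Let superscripts indicate the copy on which a function is evaluated. Since $\mathrm E(G\mid v_I)=0$,
$$
\mathrm EG^2=\mathrm E\{(F^{(1)}-F^{(2)})G^{(1)}\}.
$$
On $\{\mathcal C\subset I\}$ the exchange reverses the sign of the first factor and leaves the second unchanged. This event thus contributes zero, and Hölder's inequality gives
$$
\|G\|_2\le2\|F\|_4\,\mathrm P(\mathcal C\not\subset I)^{1/4}. \tag{A.3}
$$

*Step 2: pairs that leave $I$.* Let $I_1=(\alpha+R/2,\beta-R/2]$. We bound the expected number of open pairs between $I_1$ and $I^c$ by (A.2). The first term of (A.2) contributes at most $CR^{-2H}n^H$ from dates $t\le2n$, and at most $Cn^{-H}$ from dates $t>2n$. The second term contributes at most $Cn/N$. As $\gamma<1/4$, the total is at most $Cn^{-c}$.

*Step 3: pairs within $I$.* Say that $\{s,t\}\subset I$ crosses $\tau$ if $s\le\tau<t$. Call $\tau$ a cut if no such pair is open. Put $r=\lfloor R^{1/2}\rfloor$ and $M=\lfloor r^{\min(H,1/2)}\rfloor$. Choose dates $\tau_1,\dots,\tau_M$, spaced $r$ apart, in $[\alpha+R/2,\alpha+R]$.

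The expected number of open pairs longer than $r$ that cross some $\tau_i$ is at most $CMr^{-2H}\le Cr^{-H}$. Every other pair crosses at most one $\tau_i$. Given the copies, the events that no short open pair crosses $\tau_i$ are therefore independent. Their probabilities are at least $e^{-U_i}$, where
$$
U_i=\sum_{s\le\tau_i<t;\ s,t\in I}|Q_{st}\delta_s\delta_t|\le C\sum_{s\in I}(1+|s-\tau_i|)^{-2d}\big\{(\varepsilon_s^{(1)})^2+(\varepsilon_s^{(2)})^2\big\}.
$$

The weights $w_s=M^{-1}\sum_i(1+|s-\tau_i|)^{-2d}$ satisfy $\sum_sw_s\le C$ and $\max_sw_s\le C/M$, because $2d>1$. Let $p_1=\min(p/2,2)>1$. The von Bahr–Esseen inequality, applied to each copy separately, gives
$$
\mathrm E\Big|\sum_sw_s\{(\varepsilon_s^{(i)})^2-\mathrm E\varepsilon_1^2\}\Big|^{p_1}\le C\sum_sw_s^{p_1}\le CM^{1-p_1}.
$$
Hence $M^{-1}\sum_iU_i\le C$ outside an event of probability at most $CM^{1-p_1}$. When this bound holds, Jensen's inequality shows that all $\tau_i$ are crossed by short open pairs with conditional probability at most
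$$
\exp\Big(-\sum_ie^{-U_i}\Big)\le e^{-cM}.
$$

So there is a cut in $[\alpha+R/2,\alpha+R]$ with probability at least $1-Cn^{-c}$. The same holds for $[\beta-R,\beta-R/2]$. If both cuts exist and no open pair joins $I_1$ to $I^c$, then $\mathcal C$ lies between the cuts. The theorem follows from (A.3). ∎

### A.2 Proofs for section 3

For $I=(\alpha,\beta]$, define the restarted signal
$$
v_t^I=\sum_{\alpha<s\le t}\psi_{t-s}\eta_s+\varepsilon_t,\qquad t\in I.
$$
The pairs $(S_I,v^I)$ are independent for disjoint intervals. Each has the law of $(S,v)$ in a sample of size $|I|$.

Every component of the Gaussian part of $S_I$ has the form $\mathrm{tr}B-\eta'B\eta$. Here $B$ is symmetric and supported on $I\times I$, with $\|B\|\le C\log(1+n)$ and $\|B\|_F^2\le C|I|$. For adjacent intervals, (A.1) gives
$$
\|S_I\|_4\le C|I|^{1/2},\qquad\|S_{I\cup I'}-S_I-S_{I'}\|_2^2\le C\log(1+n). \tag{A.4}
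$$

The first lemma prepares the proof of lemma 3.1.

**Lemma A.1.** *There is a function $\tilde S_I$ of $(x_t,\varepsilon_t)_{t\in I^\circ}$ with $\|S_I-\tilde S_I\|_4\le Cn^{1/2-c}$. Let $g$ be the identity or a bounded Lipschitz function. For every $\sigma$-field $\mathcal A$ with $\mathcal V_I\subset\mathcal A\subset\mathcal V_I\vee\mathcal O_I$,*
$$
\big\|\mathrm E\{g(S_I/\sqrt n)\mid\mathcal A\}-\mathrm E\{g(S_I/\sqrt n)\mid v^I\}\big\|_2\le Cn^{-c}. \tag{A.5}
$$

*Proof.* Let $I'=(\alpha+2R,\beta-R]$. Then $\|S_I-S_{I'}\|_4\le CR^{1/2}$. Define $\tilde S_I$ by replacing $\eta_t$ in $S_{I'}$ with $\tilde\eta_t=\sum_{j=0}^Ra_jx_{t-j}$, and centering the result.

By (A.1), $\|\tilde\eta_t-\eta_t\|_2\le CR^{-d}n^H$. Writing $\tilde\eta-\eta=\Gamma\eta$ on $I'$, we obtain
$$
\|\Gamma\|_F^2\le CnR^{-2d}n^{2H}\le Cn^{1/4}.
$$
The replacement changes $B$ by $\Gamma'B+B\Gamma+\Gamma'B\Gamma$, whose Frobenius norm is at most $Cn^{1/4}\log(1+n)$. This proves the first claim.

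Apply theorem 2.1 to $g(\tilde S_I/\sqrt n)$. It shows that the conditional expectations of $g(S_I/\sqrt n)$ given any two admissible $\sigma$-fields differ by at most $Cn^{-c}$ in $L^2$. One admissible choice is
$$
\mathcal V_I\vee\sigma(\eta_s:s\le\alpha)=\sigma(v^I)\vee\sigma(\eta_s:s\le\alpha).
$$
Since $(S_I,v^I)$ is independent of $(\eta_s)_{s\le\alpha}$, (A.5) follows. ∎

**Proof of Lemma 3.1.** Split $(0,n]$ into intervals $I,I'$ of lengths $m,m'$. By (A.4) and (A.5),
$$
\mathrm E(S\mid v)=\mathrm E(S_I\mid v^I)+\mathrm E(S_{I'}\mid v^{I'})+O_{L^2}(n^{1/2-c}).
$$
The two main terms are independent. Hence $\|V_{m+m'}-V_m-V_{m'}\|\le C(m+m')^{1-c}$, where we may take $c<1$.

Repeatedly halving $j$ gives $\|V_{jm}-jV_m\|\le Cjm^{1-c}$. Interchanging $j$ and $m$, we find
$$
\|V_m/m-V_j/j\|\le C(m^{-c}+j^{-c}).
$$
This proves convergence at the stated rate. Finally, $V_n\preceq\mathrm{Var}(S)$ implies $\mathcal J\preceq\mathcal J^c$. ∎

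We need four further lemmas for theorem 3.2. Fix an integer $K$, let $I_j=(\lfloor(j-1)n/K\rfloor,\lfloor jn/K\rfloor]$, and abbreviate the subscript $I_j$ by $j$. Put
$$
\xi_j=n^{-1/2}\mathrm E(S_j\mid v^{I_j}).
$$
The symbol $o_K(1)$ denotes a term that tends to zero in probability when first $n\to\infty$ and then $K\to\infty$.

**Lemma A.2.** *The vectors $S_j/\sqrt n$ converge jointly with $n^{-H}x_{\lfloor n\cdot\rfloor}$. Their limits are $N(0,\mathcal J^c/K)$, independent of each other and of $X$. Moreover,*
$$
\log\Lambda_n(h)=h'S/\sqrt n-\tfrac12h'\mathcal J^ch+o_p(1).
$$

*Proof.* A linear combination of the Gaussian parts is a centered quadratic form with operator norm $O(n^{-1/2}\log n)$. After diagonalization, its joint characteristic function with any linear form in $\eta$ of bounded variance factorizes in the limit into two Gaussian factors. The noise parts are independent of $\eta$ and obey the classical central limit theorem. This proves the first claim.

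Let $T$ be the lower triangular Toeplitz matrix associated with $\log a_{\theta_0+h/\sqrt n}-\log a_{\theta_0}$. Its entries at lag $j$ are
$$
h'\lambda_j/\sqrt n+O\big(n^{-1}(1+j)^{-1}\big),
$$
so $\|T\|\to0$ and $\|T\|_F=O(1)$. The Gaussian part of $\log\Lambda_n(h)$ equals
$$
\mathrm{tr}\,T-\tfrac12\eta'(e^{T'}e^T-\mathrm{Id})\eta .
$$

Expand the exponentials. The terms linear in $T$ give the Gaussian part of $h'S/\sqrt n$, up to $o_p(1)$. The quadratic terms in $e^{T'}e^T$ have Frobenius norm $o(1)$ and trace
$$
\mathrm{tr}\,T^2+\mathrm{tr}\,T'T\to2(h'\lambda_0)^2+\sum_{j\ge1}(h'\lambda_j)^2 .
$$
The remaining terms have trace norm $O(\|T\|\,\|T\|_F^2)=o(1)$.

For the noise, assumption 2 and uniform integrability make the Fisher information continuous. Together with the continuous differentiability of $f_\theta^{1/2}$, this implies differentiability in quadratic mean, a centered score and the usual iid expansion (van der Vaart, 1998, lemma 7.6 and theorem 7.2). Adding the two expansions completes the proof. ∎

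**Lemma A.3.** *For every $u\in\mathbb R^k$,*
$$
\mathrm E(e^{iu'S/\sqrt n}\mid v)=\exp\big\{iu'\mathrm E(S\mid v)/\sqrt n-\tfrac12u'(\mathcal J^c-\mathcal J)u\big\}+o_p(1).
$$

*Proof.* Put $F_j=e^{iu'\tilde S_j/\sqrt n}$. All $F_i$ with $i\ne j$ are $\mathcal O_j$-measurable, and $\sigma(v)\subset\mathcal V_j\vee\mathcal O_j$. Condition on $\mathcal V_j\vee\mathcal O_j$ for one $j$ at a time and apply theorem 2.1. Together with (A.4) and lemma A.1, this gives
$$
\mathrm E(e^{iu'S/\sqrt n}\mid v)=\prod_j\mathrm E(F_j\mid\mathcal V_j)+o_p(1)=\prod_j\mathrm E(e^{iu'S_j/\sqrt n}\mid v^{I_j})+o_p(1).
$$

Let $\upsilon_j=\mathrm{Var}(u'S_j/\sqrt n\mid v^{I_j})$. By Taylor's formula and (A.4), the $j$-th factor differs from $\exp(iu'\xi_j-\upsilon_j/2)$ by at most $CK^{-3/2}$ in $L^1$.

The $\upsilon_j$ are independent with $\mathrm E\upsilon_j^2\le CK^{-2}$. By lemma 3.1, $\sum_j\mathrm E\upsilon_j\to u'(\mathcal J^c-\mathcal J)u$. Thus $\sum_j\upsilon_j=u'(\mathcal J^c-\mathcal J)u+o_K(1)$. Finally, (A.4) and (A.5) give $\sum_j\xi_j=\mathrm E(S\mid v)/\sqrt n+o_p(1)$. Letting $K\to\infty$ proves the lemma. ∎

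In case (C) we classify the blocks by the disjoint observable events
$$
E_j^+=\Big\{\min_{t\in I_j}\rho(y_t)\ge n^{H/2}\Big\},\qquad E_j^-=\{y_t=0\text{ for all }t\in I_j\}.
$$
By (2), for every $m$ and uniformly in $\theta$,
$$
\mathrm P_\theta\Big(E_j^+,\ \max_{t\in I_j}|\rho(y_t)-v_t|>n^{-3}\Big)\le C_mn^{-m}. \tag{A.6}
$$

The minimum and maximum of $X$ on $[(j-1)/K,j/K]$ are almost surely nonzero. For $j=1$, symmetry and Blumenthal's zero-one law show that $X$ takes both signs in every neighborhood of zero. This also proves $A>0$. For $j\ge2$, write $X(r)=X^*(r)+W(1)r^d/d$, with $X^*$ independent of $W(1)$. Both extrema are then strictly increasing in $W(1)$.

Since $p\ge1/H$, we have $\max_{t\le n}|\varepsilon_t|=o_p(n^H)$. Using (2), it follows that
$$
\mathrm P\big(E_j^+\,\triangle\,\{\min_{I_j}x_t>0\}\big)\to0,\qquad \mathrm P\big(E_j^-\,\triangle\,\{\max_{I_j}x_t<0\}\big)\to0. \tag{A.7}
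$$

**Lemma A.4.** *In case (C), let $g$ be bounded and Lipschitz, $F_j=g(\tilde S_j/\sqrt n)$ and $\mathcal G_j=\sigma(y)\vee\mathcal O_j$.*

*(a) There is a bounded function $Y_j$ of $y$ such that, on $E_j^+$, both $\mathrm E(F_j\mid\mathcal G_j)$ and $\mathrm E(F_j\mid v^{I_j})$ equal $Y_j+o_p(1)$.*

*(b) On $E_j^-$, $\mathrm E(F_j\mid\mathcal G_j)=\mathrm EF_j+o_p(1)$.*

*Proof.* Write $I=I_j=(\alpha,\beta]$ and $F=F_j$.

(a) Let $\pi$ be the density of $x_I$ and $\Sigma$ its covariance matrix. Since $\|D\|\le\sum_j|a_j|<\infty$, we have $\|\Sigma^{-1}\|\le C$. A version of $\mathrm E(F\mid v_I)$ is
$$
\phi(v_I)=\frac{\int F(v_I-e,e)\,\pi(v_I-e)\,\mathrm P_{\varepsilon_I}(de)}{\int\pi(v_I-e)\,\mathrm P_{\varepsilon_I}(de)} .
$$
For a vector $b$, put $\Xi_b=\exp(-b'\Sigma^{-1}x_I-b'\Sigma^{-1}b/2)$. Then
$$
\phi(v_I+b)=\frac{\mathrm E\{F(x_I+b,\varepsilon_I)\,\Xi_b\mid v_I\}}{\mathrm E(\Xi_b\mid v_I)} .
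$$

Take suprema over $|b|\le n^{-2}$. The vector $\Sigma^{-1}x_I$ is Gaussian with bounded covariance operator, so $\mathrm E\sup_b|\Xi_b-1|\to0$. The shift changes $\tilde\eta$ by at most $C|b|$. It therefore changes $\tilde S_I$ by at most $Cn^{-2}(1+|\tilde\eta|)\log n=o_p(1)$. Hence
$$
\sup_{|b|\le n^{-2}}|\phi(v_I+b)-\phi(v_I)|=o_p(1).
$$
By (A.6), $Y_j=\phi((\rho(y_t))_{t\in I})$ equals $\phi(v_I)+o_p(1)$ on $E_j^+$.

Given $(x,\varepsilon)$, the law of $y$ depends only on $v$. Theorem 2.1 thus gives
$$
\mathrm E(F\mid\mathcal G_j\vee\mathcal V_I)=\mathrm E(F\mid\mathcal O_I\vee\mathcal V_I)=\phi(v_I)+o_p(1).
$$
Multiply by $\mathbf 1(E_j^+)$, replace $\phi(v_I)$ by $Y_j$, and condition on $\mathcal G_j$. All variables are bounded, so this proves the first assertion. The second follows from lemma A.1.

(b) On $E_j^-$ the vector $y_I$ is constant. It therefore suffices to show that
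$$
\mathrm E\{(F-\mathrm EF)\,G\,\mathbf 1(E_j^-)\}\to0 \tag{A.8}
$$
uniformly over complex $G$ with $|G|\le1$ that are measurable with respect to $\mathcal O_I\vee\sigma(y_t:t\notin I)$.

Let $\mathcal T$ consist of $m$ approximately equally spaced dates in $I$. By (A.7) and the continuity of $X$, we may replace $E_j^-$ by $\{\max_{\mathcal T}x_t<0\}$. The resulting error vanishes as $n\to\infty$ and then $m\to\infty$.

Let $\Pi$ be the orthogonal projection of $\mathbb R^n$ onto
$$
\mathcal W=\{Dz:\ z\text{ is supported on }I\setminus\mathcal T\}.
$$
For $t\notin I\setminus\mathcal T$, the $t$-th row of $D^{-1}$ is orthogonal to $\mathcal W$. Thus $\Pi\eta$ is independent of all these $x_t$.

Let $e_t$ be the coordinate vectors. If $w=Dz\in\mathcal W$ has unit norm, then $|z_s|\le\|x_s\|_2\le Cn^H$. Consequently $|w_t|\le C(t-\beta)^{-d}n^H$ for $t>\beta$, while $w_t=0$ for $t\le\alpha$. Since $\mathrm{tr}\,\Pi=|I|-m$,
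$$
\sum_{t\in I}|(\mathrm{Id}-\Pi)e_t|^2=m+\sum_{t>\beta}|\Pi e_t|^2\le m+\sum_{l\ge1}\min(1,Cl^{-2d}n^{2H})\le m+Cn^{1-1/(2d)} .
$$
For each matrix $B$ appearing in $S_I$, it follows that
$$
\|B-\Pi B\Pi\|_F\le2\|B\|\,(m+Cn^{1-1/(2d)})^{1/2}=o(\sqrt n).
$$
So $F$ is within $o(1)$ in $L^2$ of a bounded function of $(\Pi\eta,\varepsilon_I)$. That function is independent of $(G,x_{\mathcal T})$, which proves (A.8). ∎

**Lemma A.5.** *Let $U$ be a unit cube with $\theta_0+U/\sqrt n\subset\Theta^+$. Let $\omega_U(\delta)$ be the modulus of continuity of $Z_n^{1/(2k)}$ on $U$. Then $\mathrm E\,\omega_U(\delta)^{2k}\le C\delta^k$.*

*Proof.* The complete-data score $S(\theta)$ at $\theta$ satisfies $\mathrm E_\theta|S(\theta)|^{2k}\le Cn^k$, uniformly on $\Theta^+$. With $\theta=\theta_0+h/\sqrt n$,
$$
\mathrm E\big|\nabla\Lambda_n^{1/(2k)}(h)\big|^{2k}=(2k)^{-2k}\,\mathrm E_\theta|S(\theta)/\sqrt n|^{2k}\le C .
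$$
Morrey's inequality bounds the modulus of continuity of $\Lambda_n^{1/(2k)}$ on $U$ by
$$
C\delta^{1/2}\,\|\nabla\Lambda_n^{1/(2k)}\|_{L^{2k}(U)} .
$$
By (3), $Z_n^{1/(2k)}(h)$ is the conditional $L^{2k}$ norm of $\Lambda_n^{1/(2k)}(h)$ given $y$. The triangle inequality for this norm gives the claim, and also shows that the likelihood is almost surely continuous. ∎

**Proof of Theorem 3.2.** We first show that, for every $u$,
$$
\mathrm E\big\{e^{iu'(S/\sqrt n-\Delta_n)}\mid y\big\}=\exp\big\{-\tfrac12u'(\mathcal J^c-A_n\mathcal J)u\big\}+o_p(1). \tag{A.9}
$$
In case (D) this is lemma A.3.

In case (C), let $\mathcal K^\pm$ be the set of $j$ for which $E_j^\pm$ occurs, and let $\mathcal K^0$ contain the other indices. By (A.7), these sets converge in law to the classification of the blocks by the sign of $X$.

In the limit, each block in $\mathcal K^0$ meets the zero set of $X$. That set is closed and almost surely has Lebesgue measure zero. Hence
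$$
|\mathcal K^0|/K=o_K(1),\qquad |\mathcal K^+|/K=A_n+o_K(1).
$$
Lemma A.2 now has two consequences. First, $(S/\sqrt n,A_n)$ converges to a pair of independent variables with laws $N(0,\mathcal J^c)$ and that of $A$. Second, using (A.4) for uniform integrability,
$$
\lim_{K\to\infty}\limsup_{n\to\infty}\mathrm E\Big|n^{-1/2}\sum_{j\in\mathcal K^0}S_j\Big|=0. \tag{A.10}
$$

Let $F_j=e^{iu'\tilde S_j/\sqrt n}$. Work separately on each of the finitely many observable events that fix the classification. Condition successively on $\mathcal G_j$, $j\notin\mathcal K^0$, and apply lemma A.4. With (A.10), this gives
$$
\mathrm E(e^{iu'S/\sqrt n}\mid y)=\prod_{j\in\mathcal K^+}\mathrm E(F_j\mid v^{I_j})\prod_{j\in\mathcal K^-}\mathrm EF_j+o_K(1).
$$
Apply lemma A.3 to the restarted blocks, and lemma A.2 to the second product. The right-hand side becomes
$$
\exp\Big\{iu'\sum_{j\in\mathcal K^+}\xi_j-\tfrac12u'(\mathcal J^c-A_n\mathcal J)u\Big\}+o_K(1).
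$$

Next, apply lemma A.4 to coordinatewise truncations of the identity and condition on $y$. The truncation can be removed by (A.4). Thus $\mathrm E(S_j\mid y)/\sqrt n$ equals $\xi_j+o_p(1)$ on $E_j^+$, and $o_p(1)$ on $E_j^-$. By (A.10),
$$
\Delta_n=\sum_{j\in\mathcal K^+}\xi_j+o_K(1).
$$
This proves (A.9), since its terms do not depend on $K$.

By Fubini's theorem and Lévy's continuity theorem along subsequences, (A.9) has the following consequence. The conditional law of $S/\sqrt n-\Delta_n$ is within $o_p(1)$ of $N(0,\mathcal J^c-A_n\mathcal J)$ in bounded Lipschitz distance.

The variables $\Lambda_n(h)$ are uniformly integrable, because they are nonnegative with mean one and their weak limit also has mean one. Furthermore, $\Delta_n$ is bounded in $L^2$. We may therefore truncate $\Lambda_n(h)$ in (3), use lemma A.2, and remove the truncation. This yields
$$
Z_n(h)=\exp\big\{h'\Delta_n+\tfrac12h'(\mathcal J^c-A_n\mathcal J)h-\tfrac12h'\mathcal J^ch\big\}+o_p(1),
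$$
which is (4) for fixed $h$. Lemma A.5 makes it uniform on compact sets.

Finally, let $g$ be continuous on $[0,1]$. By (A.9) and the asymptotic independence of $S/\sqrt n$ and $A_n$,
$$
\begin{aligned}
\mathrm E\{e^{iu'\Delta_n}g(A_n)\}&=\mathrm E\big\{e^{iu'S/\sqrt n}\,e^{u'(\mathcal J^c-A_n\mathcal J)u/2}\,g(A_n)\big\}+o(1)\\
&\to\mathrm E\{e^{-Au'\mathcal Ju/2}g(A)\}.
\end{aligned}
$$
This identifies the joint limit. ∎

For theorem 3.3 it remains to control the likelihood away from $\theta_0$. Let $\Omega_n$ be the whole sample space in case (D). In case (C), let $\Omega_n=\bigcup_{j\le K}E_j^+$.

**Lemma A.6.** *Under assumptions 1 to 4, for fixed $K$, every $m$ and all large $n$,*
$$
\mathrm E\{Z_n(h)^{1/2}\,\mathbf 1(\Omega_n)\}\le C_m|h|^{-m}
$$
*whenever $|h|\ge1$ and $\theta=\theta_0+h/\sqrt n$ lies in a fixed small neighborhood of $\Theta$.*

*Proof.* Each $\varphi_\theta(\mu)$ is continuously differentiable in $\theta$. By assumption 4, finitely many polynomials give a derivative of full rank at $\theta_0$. By compactness, finitely many more separate $\theta_0$ from all parameters outside a small ball. The resulting vector $\Phi(\theta)$ of values $\varphi_\theta(\mu)$ satisfies
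$$
|\Phi(\theta)-\Phi(\theta_0)|\ge c_1|\theta-\theta_0|
$$
on a neighborhood of $\Theta$, for some $c_1>0$.

Estimate each entry by averaging $e^{i\mu(L)v_t}$ over those $t$ for which all required lags lie in a given block. By the choice of $\nu$, the moving average coefficients of $\mu(L)x_t$ are $O((1+j)^{-2})$, uniformly in $\theta$. The bias of the $t$-th summand is therefore $O(t^{-3})$.

Decompose each centered summand into martingale differences for the filtration of $(\eta,\varepsilon)$. The difference at lag $j$ has $L^m$ norm at most $C_m(1+j)^{-2}$. Indeed, the summand is bounded, is Lipschitz in $\mu(L)x_t$, and involves only finitely many lags of $\varepsilon$. Burkholder's inequality, applied for each $j$ and then summed over $j$, bounds the $L^m(\mathrm P_\theta)$ error of the average by $C_mn^{-1/2}$.

In case (D), let $\hat\Phi$ be this estimator computed on the whole sample. In case (C), use the first block for which $E_j^+$ occurs, with $\rho(y_t)$ in place of $v_t$. By (A.6) and $|h|\le C\sqrt n$, for $\vartheta\in\{\theta_0,\theta\}$,
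$$
\mathrm P_\vartheta\big(\Omega_n,\ |\hat\Phi-\Phi(\vartheta)|\ge c_1|h|/(2\sqrt n)\big)\le C_m|h|^{-m}.
$$
Let $\mathcal R=\{|\hat\Phi-\Phi(\theta_0)|\ge c_1|h|/(2\sqrt n)\}$. The Cauchy–Schwarz inequality gives
$$
\mathrm E\{Z_n(h)^{1/2}\mathbf 1(\Omega_n)\}\le\mathrm P_{\theta_0}(\Omega_n\cap\mathcal R)^{1/2}+\mathrm P_\theta(\Omega_n\setminus\mathcal R)^{1/2}.
$$
Both terms are bounded by the preceding display. Since $m$ is arbitrary, the lemma follows. ∎

**Proof of Theorem 3.3.** The matrix $\mathcal J$ does not depend on $q$, so we may prove its definiteness in case (D). Suppose that $\mathcal Jh=0$ for some $h\ne0$. Theorem 3.2 then gives $Z_n(sh)\to1$ in probability for every $s$. By Fatou's lemma, this contradicts lemma A.6 for large $s$.

Cover $\sqrt n(\Theta-\theta_0)$ by cubes of the unit lattice. In a cube $U$ at a large distance $r$ from the origin, choose a grid of mesh $r^{-2}$ with at most $Cr^{2k}$ points. If $\sup_UZ_n\ge1$, then either $Z_n^{1/(2k)}\ge1/2$ at a grid point or $\omega_U(r^{-2})\ge1/2$. Lemma A.5 and lemma A.6, with $m=4k$, give
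$$
\mathrm P\Big(\Omega_n,\ \sup_UZ_n\ge1\Big)\le Cr^{-2k}.
$$
Summing over the cubes, we obtain
$$
\mathrm P\Big(\Omega_n,\ \sup_{|h|\ge r,\ \theta_0+h/\sqrt n\in\Theta}Z_n(h)\ge1\Big)\le Cr^{-k}.
$$

By (A.7) and $A>0$, $\lim_K\liminf_n\mathrm P(\Omega_n)=1$. Since $Z_n(0)=1$, the sequence $\sqrt n(\hat\theta_n-\theta_0)$ is tight. The same is true of the maximizer under any restriction that $\theta_0$ satisfies.

The smallest eigenvalue of $A_n\mathcal J$ is bounded away from zero in probability. Maximizing the locally uniform expansion (4) therefore gives (5), and theorem 3.2 gives $(A_n\mathcal J)^{-1/2}\Delta_n\xrightarrow{d}\zeta$.

Up to $o_p(1)$, twice the log likelihood ratio is the squared norm of the projection of $(A_n\mathcal J)^{-1/2}\Delta_n$ onto a fixed subspace of dimension $k_0$. Its limit is thus $\chi^2_{k_0}$. ∎

### A.3 Proofs for section 4

**Proof of Theorem 4.1.** The divergence between Bernoulli laws with log odds $z_1,z_2$ is at most
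$$
\tfrac12(z_1-z_2)^2\sup_ze^{-|z|},
$$
where $z$ ranges between $z_1$ and $z_2$. Observing $x^*$ in addition to $y$ can only increase the divergence. It is therefore at most
$$
C(\sigma_1-\sigma_2)^2\sum_{t\le n}\mathrm E\{(x_t^*)^2e^{-c|x_t^*|}\}.
$$
By (A.1), the density of $x_t^*$ is bounded by $Ct^{-H}$, which proves the inequality.

Two sequences of laws with bounded divergence cannot be separated by tests whose error probabilities both tend to zero. Taking $|\sigma_1-\sigma_2|$ of order $(\sum_{t\le n}t^{-H})^{-1/2}$ gives the rate bounds. For $d>3/2$ the sum is bounded, so even two fixed values of $\sigma$ cannot be separated. ∎
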